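\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\cP}{\mathcal P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Pat}{\operatorname{Pat}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\Res}{\operatorname{Res}}

\title{\Large\textsc{Real Polynomials with a Given Set of Periods\\ Form a Connected Set}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider real polynomials of any fixed degree and shape which map an interval to itself and have only real critical points. We prove that those with a prescribed set of periods form a connected set, and that so do those with a prescribed over-rotation interval. The second statement was previously known for unimodal families and for truncations of the bimodal horseshoe. We also show that the polynomials which exhibit all, or none, of finitely many given patterns of periodic orbits form connected sets. The main tool is a continuation argument for the fixed points of two deformations of Thurston's pull-back map.
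\end{abstract}

\section{Introduction}

The real polynomials $f$ of degree $d$ which map $I=[-1,1]$ to itself, preserve its boundary and satisfy
\begin{equation}\label{e.f}
f'(x)=a\prod_{i=1}^{d-1}(x-c_i),\qquad -1\le c_1\le\dots\le c_{d-1}\le 1,
\end{equation}
are the basic models for multimodal interval maps. For $d=2$, periodic orbits are created and never destroyed as the parameter increases \cite{MTh,Ts}. For larger $d$ the parameter space has no natural order. Milnor proposed to express monotonicity by the connectedness of level sets, and conjectured this for topological entropy. The cubic case was studied in \cite{DGMT} and settled by Milnor and Tresser \cite{MTr}. Bruin and van Strien \cite{BvS} proved the general case, and Kozlovski \cite{K} later gave a shorter proof.

Entropy, however, says little about which periodic orbits are present. It vanishes on the whole period-doubling regime. Moreover, there are cubic maps of entropy $\log2$ with no odd period above $1$, whereas period $3$ is compatible with the smaller entropy $\log\frac{1+\sqrt5}2$. The classical invariants that do record periodic orbits are the Sharkovskii type and the over-rotation interval of Blokh and Misiurewicz \cite{BM}. Blokh and Snider \cite{BS} proved monotonicity of the over-rotation interval in certain unimodal families. Bhattacharya and Blokh \cite{BB} proved that its level sets are connected among the truncations of the piecewise linear bimodal horseshoe, using an explicit list of the bimodal over-twist patterns. To our knowledge, the monotonicity problem for these two invariants has remained open for polynomials of degree $d\ge3$.

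Here we solve it in every degree, on the compact parameter space of Milnor and Tresser. As in \cite{BvS,K}, we rely on density of hyperbolicity \cite{KSS}. In place of a piecewise linear model family we use Thurston's pull-back map on finite configurations of points \cite{MS,BMS}. We deform it in two ways, by expanding the laps and by filling the valleys of the graph with plateaus. Degree theory then gives connected sets of polynomials along which no periodic pattern is lost, or none is gained.

\section{Main Results}

Fix $d\ge2$ and $\varepsilon\in\{\pm1\}$, and put $s_i=\varepsilon(-1)^{d-i}$ for $0\le i\le d$. Let $\cP$ be the compact set of real polynomials satisfying (\ref{e.f}) with
\[
\varepsilon a\ge0,\qquad f(I)\subseteq I,\qquad f(-1)=s_0,\qquad f(1)=s_d .
\]
The value $a=0$ occurs only for even $d$, and gives the constant map $\varepsilon$. Put $c_0=-1$ and $c_d=1$. The \emph{laps} of $f$ are the possibly degenerate intervals $L_i(f)=[c_{i-1},c_i]$, $1\le i\le d$, and $s_if'\ge0$ on $L_i(f)$.

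By \cite[Appendix A]{MTr}, including its Addendum on multiple critical points, the map $f\mapsto(f(c_i))_{i=0}^d$ is a homeomorphism from $\cP$ onto the convex polytope
\[
V=\{v\in I^{d+1}\mid v_0=s_0,\ v_d=s_d,\ s_i(v_i-v_{i-1})\ge0\text{ for }1\le i\le d\}.
\]
The vector $(s_i)$ corresponds to the Chebyshev map, which we denote by $T$. The monotone maps in $\cP$ correspond to a convex set, which we denote by $\mathcal M$. We write $\cP^\circ$ for the set of non-constant maps with $-1<c_1<\dots<c_{d-1}<1$.

A \emph{cycle} is a periodic orbit in $I$. The \emph{pattern} of a cycle $y_1<\dots<y_n$ is the cyclic permutation $\pi$ with $f(y_i)=y_{\pi(i)}$. Let $\Pat(f)$ be the set of patterns of cycles of $f$. For a set $\Pi$ of patterns put
\[
E(\Pi)=\{f\in\cP\mid\Pi\subseteq\Pat(f)\},\qquad
N(\Pi)=\{f\in\cP\mid\Pi\cap\Pat(f)=\emptyset\}.
\]
We regard the empty set as connected.

\begin{thm}\label{t.patterns}
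For every finite set $\Pi$ of patterns, $E(\Pi)$ and $N(\Pi)$ are connected, and so are their intersections with $\cP^\circ$. If $E(\Pi)$ is non-empty, it contains $T$.
\end{thm}

The proof is given in Section~\ref{s.surgery}. Recall Sharkovskii's order
\[
3\succ5\succ7\succ\dots\succ2\cdot3\succ2\cdot5\succ\dots\succ2^\infty\succ\dots\succ4\succ2\succ1 .
\]
The set of periods of an interval map has the form $\{n\in\mathbb N\mid n\preceq\tau\}$, where $\tau\in\mathbb N\cup\{2^\infty\}$ is its \emph{Sharkovskii type} \cite{ALM}.

\begin{thm}\label{t.periods}
For every $\tau\in\mathbb N\cup\{2^\infty\}$, the set of maps in $\cP$ of Sharkovskii type $\tau$ is connected.
\end{thm}

Suppose a cycle has period $q\ge2$, and that $f(y)-y$ and $f^2(y)-f(y)$ have opposite signs at exactly $2p$ of its points $y$. Then $(p,q)$ is its \emph{over-rotation pair} and $p/q$ its \emph{over-rotation number}. Let $r(f)$ be the infimum of these numbers, with $r(f)=\frac12$ if all cycles are fixed points. The \emph{over-rotation interval} of $f$ is $[r(f),\frac12]$.

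\begin{thm}\label{t.rotation}~
\begin{enumerate}
\item[(a)] Let $\Phi:\cP\to\R$ be continuous, and suppose that $\Pat(f)\subseteq\Pat(g)$ implies $\Phi(f)\le\Phi(g)$. Then every level set of $\Phi$ is connected.
\item[(b)] The function $r$ is continuous on $\cP$, and the maps in $\cP$ with a given over-rotation interval form a connected set.
\end{enumerate}
\end{thm}

Theorems~\ref{t.periods} and \ref{t.rotation} are proved in Section~\ref{s.levels}.

\begin{rem}\rm~
\begin{enumerate}
\item[(a)] Entropy satisfies the hypotheses of Theorem~\ref{t.rotation}(a) \cite{ALM,MTh}. This special case is known \cite{BvS,K}.
\item[(b)] Those papers also treat entropy on $\cP^\circ$. We claim Theorems~\ref{t.periods} and \ref{t.rotation} only on $\cP$.
\item[(c)] The constant map may be removed from all statements. It has a connected punctured neighbourhood consisting of contractions, on which $\Pat$ is constant.
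\end{enumerate}
\end{rem}

The central step needs some more terminology. The pattern of period $1$ is called \emph{trivial}. So is the pattern of period $2$ when the maps in $\cP$ exchange $\pm1$. Every map in $\cP$ exhibits the trivial patterns, and maps in $\mathcal M$ exhibit no others. A cycle with non-trivial pattern, or with negative multiplier, lies in $(-1,1)$.

A pattern of period $2m$ is a \emph{doubling} of $\rho$ if it permutes the pairs $\{1,2\},\dots,\{2m-1,2m\}$ according to $\rho$. A map exhibiting it also exhibits $\rho$, because the intervals spanned by the pairs are disjoint and each covers its successor. If a cycle $Q$ of period $m$ has negative multiplier, then $f$ cyclically permutes the $2m$ germs of one-sided neighbourhoods of its points. This defines a doubling $D(Q)$ of the pattern of $Q$.

We say that $f$ is \emph{dominated} by $f_*$ if $\Pat(f_*)$ contains $\Pat(f)$, and also contains $D(Q)$ for every cycle $Q$ of $f$ with negative multiplier. A polynomial is \emph{critically finite} if all its critical orbits are finite.

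\begin{prop}\label{p.main}
Let $f_*\in\cP$ be non-constant and critically finite.
\begin{enumerate}
\item[(a)] Let $\Pi\subseteq\Pat(f_*)$ be a finite set of non-trivial patterns. There is a connected subset of $\cP$ containing $f_*$ and $T$ in which every map has, for each $\pi\in\Pi$, a cycle of pattern $\pi$ with multiplier $\le0$.
\item[(b)] There is a connected subset of $\cP$ which contains $f_*$, meets $\mathcal M$, and consists of maps dominated by $f_*$.
\end{enumerate}
\end{prop}

\section{Pull-Back Maps and Plateau Homotopies: Proof of Proposition~\ref{p.main}}\label{s.pullback}

We call a cycle \emph{neutral} if its multiplier is $\pm1$, and use the following standard facts \cite{Mi}. A polynomial of degree at least $2$ has finitely many non-repelling cycles. It has no neutral cycle if it is \emph{hyperbolic}, that is, if all critical orbits tend to attracting cycles or to infinity. If it is critically finite, each multiplier is $0$ or has modulus greater than $1$.

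\begin{lem}\label{l.limit}
Let $f_k\to f$ in $C^1$, where all these maps are polynomial self-maps of $I$. Let $Q_k$ be cycles of $f_k$ with the same pattern $\pi$, converging to a set $Q$. Then one of the following holds.
\begin{enumerate}
\item[(i)] $Q$ is a cycle of pattern $\pi$.
\item[(ii)] $Q$ is a cycle with multiplier $-1$ and $D(Q)=\pi$, and the multipliers of the $Q_k$ tend to $1$.
\end{enumerate}
\end{lem}

\begin{proof}
The set $Q$ is a cycle of $f$, say of period $m$ and multiplier $\lambda$. The points of $Q_k$ that converge to a given $y\in Q$ are cyclically permuted by $f_k^m$, and their number $l$ does not depend on $y$. If $l=1$ we have (i). Suppose $l\ge2$. Then $\lambda\ne0$, since otherwise $f_k^m$ would be a contraction near $y$. So $f_k^m$ is monotone near $y$, which forces $l=2$. Since $f_k^m$ exchanges the two points, $\lambda=-1$. Near each point of $Q$ the maps $f_k$ and $f$ have the same orientation, so $\pi=D(Q)$. The multipliers of the $Q_k$ tend to $\lambda^2$.
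\end{proof}

A cycle in $(-1,1)$ with multiplier different from $1$ persists under perturbation. Together with the lemma this gives:
\begin{equation}\label{e.local}
\parbox{0.85\textwidth}{If $f\in\cP$ has no neutral cycle, then for each $\pi$ the truth of ``$\pi\in\Pat(g)$'' is constant for $g$ near $f$.}
\end{equation}

The next lemma is the usual continuation principle for the Brouwer degree.

\begin{lem}\label{l.degree}
Let $\Omega\subseteq\R^n\times[0,1]$ be relatively open, let $W:\Omega\to\R^n$ be continuous, and put $Z=W^{-1}(0)$. Let $K\subseteq Z$ be compact, and either open in $Z$ or a component of $Z$. Suppose that $K$ misses $\{t=1\}$, and that its points on $\{t=0\}$ are isolated zeros of $W(\cdot,0)$. Then the local degrees of $W(\cdot,0)$ at these points add up to zero.
\end{lem}

\begin{proof}
If $K$ is open in $Z$, this is the homotopy invariance of the degree on varying domains. A compact component of the locally compact space $Z$ has arbitrarily small compact open neighbourhoods, so the second case reduces to the first.
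\end{proof}

We first use it to count cycles with signs, an idea familiar from \cite{MY}.

\begin{lem}\label{l.negative}
Let $f\in\cP$ be non-constant and critically finite, and let $\pi$ be non-trivial. Suppose $f$ has a cycle of pattern $\pi$, or a cycle $Q$ with negative multiplier and $D(Q)=\pi$. Then $f$ has a cycle of pattern $\pi$ with multiplier $\le0$.
\end{lem}

\begin{proof}
Put $f_t=(1-t)f$, and let $n$ be the period of $\pi$. Let $K$ be the set of $(y,t)$ such that $y$ is the leftmost point of a cycle $Q$ of $f_t$ of one of two kinds. Either $Q$ has pattern $\pi$, or $Q$ has multiplier $\le-1$ and $D(Q)=\pi$. All these cycles lie in $(-1,1)$. The set $K$ is compact by Lemma~\ref{l.limit}. It meets $\{t=0\}$ and misses $\{t=1\}$.

If $\pi$ is not a doubling, only the first kind occurs, and $K$ is open in the zero set of $W(y,t)=f_t^n(y)-y$. At $t=0$, a cycle with multiplier $\lambda$ has local degree $\operatorname{sign}(\lambda-1)$.

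If $\pi$ is a doubling, write $n=2m$ and put
\[
G=f_t^m(y)-y,\qquad H=1+\int_0^1(f_t^m)'(y+uG)\,du,\qquad W=\max\{-G,H\}.
\]
Then $GH=f_t^{2m}(y)-y$. The function $W$ vanishes exactly when either $G>0$ and $f_t^{2m}(y)=y$, or $G=0$ and $(f_t^m)'(y)\le-1$. Hence $K\subseteq W^{-1}(0)$.

A zero of $W$ close to a point of the first kind is again of the first kind. A zero close to a point of the second kind, with cycle $Q$, has two possibilities. Either it is of the second kind, or it is the leftmost point of a cycle of period $2m$ near $Q$, and this cycle has pattern $D(Q)$. So $K$ is open in $W^{-1}(0)$.

Now let $t=0$. Near a point of the first kind $W=H$, and the local degree is again $\operatorname{sign}(\lambda-1)$. At a point of the second kind the multiplier is less than $-1$. So $W=-G$ nearby, and the local degree is $+1$.

In both cases Lemma~\ref{l.degree} gives a point of local degree $-1$. This is a cycle of pattern $\pi$ with $\lambda<1$. Since $f$ is critically finite, $\lambda\le0$.
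\end{proof}

We now define two homotopies $w^\pm:V\times[0,1]\to V$. Conjugating by $x\mapsto-x$ if necessary, which reflects all patterns, we may assume that $s_0=1$ or $s_d=1$. Put $h_i=\max_{j\le i}v_j$ if $s_d=1$, and $h_i=\max_{j\ge i}v_j$ otherwise. Define
\[
w_i^+(v,t)=(1-t)v_i+ts_i,\qquad w_i^-(v,t)=\max\{v_i,\ h_i-2(1-t)\}.
\]
The second formula deforms $v$ to its monotone envelope by inserting plateaus, a standard device in rotation theory \cite{ALM,GJS}.

Both homotopies start at $v$. At $t=1$ they give $T$ and an element of $\mathcal M$, respectively. The interval spanned by $w^+_{i-1}$ and $w^+_i$ contains the one spanned by $v_{i-1}$ and $v_i$. Put $\eta_i=h_{i-1}-2(1-t)$ if $s_d=1$, and $\eta_i=h_i-2(1-t)$ otherwise. Then
\begin{equation}\label{e.plateau}
w^-_{i-1}=\max\{v_{i-1},\eta_i\},\qquad w^-_i=\max\{v_i,\eta_i\}.
\end{equation}
In particular $w^-$ does take values in $V$.

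Let $f_*$ be as in the proposition. A \emph{marking} is a finite set $X=\{p_0<\dots<p_N\}\subset I$ which contains all $c_i(f_*)$, $0\le i\le d$, and satisfies $f_*(X)\subseteq X$. Write $f_*(p_j)=p_{\sigma(j)}$ and $c_i(f_*)=p_{k_i}$. For $0<j<N$ choose a label $\ell(j)$ with $p_j\in L_{\ell(j)}(f_*)$. Put
\[
\Delta=\{x\mid-1=x_0\le x_1\le\dots\le x_N=1\},\qquad
u(x)=(x_{\sigma(k_i)})_{i=0}^d\in V.
\]
We regard $\Delta$ as a simplex in $\R^{N-1}$.

Fix one of the two signs. Let $f_{x,t}\in\cP$ correspond to $w^\pm(u(x),t)$. Let $\Omega$ be the relatively open set of $(x,t)\in\Delta\times[0,1]$ for which $f=f_{x,t}$ is not constant. On $\Omega$, let $g_i(y)$ be the unique point $z\in L_i(f)$ that minimises $|f(z)-y|$. It depends continuously on $(x,t,y)$, and $s_ig_i$ is non-decreasing in $y$. Define
\[
\Theta^\pm(x,t)_j=g_{\ell(j)}(x_{\sigma(j)})\qquad(0<j<N).
\]
The labels are non-decreasing in $j$, and $\sigma$ is monotone with direction $s_i$ on the indices labelled $i$. Hence $\Theta^\pm$ maps $\Omega$ continuously into $\Delta$. At $t=0$ both maps equal Thurston's pull-back map. Let
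\[
Z^\pm=\{(x,t)\in\Omega\mid\Theta^\pm(x,t)=x\}.
\]
Then $(p,0)\in Z^\pm$ and $f_{p,0}=f_*$. We write $J_j=[x_{j-1},x_j]$ and $J_j^*=[p_{j-1},p_j]$.

\begin{lem}\label{l.fixed}
Write $f=f_{x,t}$.
\begin{enumerate}
\item[(i)] If $(x,t)\in Z^+$, then $f(x_j)=x_{\sigma(j)}$ for all $j$, and $x_j\in L_{\ell(j)}(f)$ for $0<j<N$.
\item[(ii)] If $(x,t)\in Z^-$, then $x_{k_i}=c_i(f)$ for all $i$. If moreover $J_j$ is non-degenerate and $J_j^*\subseteq L_i(f_*)$, then $J_j\subseteq L_i(f)$, and $f(J_j)$ lies in the interval spanned by $x_{\sigma(j-1)}$ and $x_{\sigma(j)}$.
\end{enumerate}
\end{lem}

\begin{proof}
If $p_j\in L_i(f_*)$, then $x_{\sigma(j)}$ lies between $u_{i-1}$ and $u_i$. For the sign $+$ it therefore belongs to $f(L_i(f))$, which proves (i).

For the sign $-$, formula (\ref{e.plateau}) shows that
\begin{equation}\label{e.clip}
f(g_i(y))=\max\{y,\eta_i\}\quad\text{for $y$ between $u_{i-1}$ and $u_i$.}
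\end{equation}
In particular $g_i(u_{i-1})=c_{i-1}(f)$ and $g_i(u_i)=c_i(f)$. Also, if $L_i(f_*)$ is degenerate then $u_{i-1}=u_i$, so $L_i(f)$ is degenerate.

It follows that $g_i(x_{\sigma(j)})$ is the same for all $i$ with $p_j\in L_i(f_*)$, and that
\begin{equation}\label{e.crit}
\Theta^-(x,t)_{k_i}=c_i(f)\quad\text{for all }(x,t)\in\Omega .
\end{equation}
Thus at a fixed point $J_j$ has endpoints $g_i(x_{\sigma(j-1)})$ and $g_i(x_{\sigma(j)})$. By (\ref{e.clip}), $f(J_j)$ is the image under $y\mapsto\max\{y,\eta_i\}$ of the interval spanned by $x_{\sigma(j-1)}$ and $x_{\sigma(j)}$. Such an image is either a point or a subset of the interval.
\end{proof}

For a fixed point with $t=0$ both parts apply. So $f_{x,0}$ is critically finite, and $\{x_0,\dots,x_N\}$ is a marking for it. This marking has fewer points than $X$ if $x\in\partial\Delta$.

The next lemma is the infinitesimal form of Thurston's contraction principle \cite{DH}. We include the proof, which follows the method of Tsujii \cite{Ts}, because multiple critical points and additional marked points occur.

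\begin{lem}\label{l.index}
If $(x,0)\in Z^\pm$ and $x\in\inte\Delta$, then $x$ is an isolated zero of $y\mapsto y-\Theta^\pm(y,0)$, of local degree $+1$.
\end{lem}

\begin{proof}
Let $f=f_{x,0}$, and let $m_j$ be the order of vanishing of $f'$ at $x_j$, so that $\sum m_j=d-1$. By (\ref{e.crit}), for $y$ near $x$ the polynomial $g=f_{y,0}$ and the configuration $y'=\Theta^\pm(y,0)$ satisfy
\[
g(y'_j)=y_{\sigma(j)},\qquad g^{(k)}(y_j')=0\quad(1\le k\le m_j),\qquad 0\le j\le N.
\]
These are $N+d$ equations in the $N+d$ unknowns $(g,y')$. Let $\dot g,\xi',\xi$ be variations of $g,y',y$, where $\xi$ and $\xi'$ vanish at the indices $0$ and $N$. The linearised equations say that
\begin{equation}\label{e.linear}
\dot g(z)=\xi_{\sigma(j)}-\xi_j'f'(z)+O\big((z-x_j)^{m_j+1}\big)\qquad(0\le j\le N).
\end{equation}
If $\xi=0$, then $\dot g/f'$ is a polynomial of degree at most $1$ with value $-\xi_j'$ at $x_j$. It vanishes at $\pm1$, so $\dot g=0$ and $\xi'=0$. By the implicit function theorem, $\Theta^\pm(\cdot,0)$ is smooth near $x$, with derivative $\xi\mapsto\xi'$.

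Let $\mathcal Q$ be the space of rational functions which are integrable over $\C$ and have poles only among the $x_j$. These are the functions $q=\sum b_j/(z-x_j)$ with $\sum b_j=\sum b_jx_j=0$. The pairing $\langle q,\xi\rangle=\sum b_j\xi_j$ identifies $\mathcal Q$ with the dual of the complexified tangent space. Put
\[
(\mathcal Lq)(w)=\sum_{f(z)=w}\frac{q(z)}{f'(z)^2}.
\]
A change of variables gives $\int_B|\mathcal Lq|\le\int_{f^{-1}(B)}|q|$ for every disc $B$. Hence $\mathcal L$ preserves $\mathcal Q$. Moreover $\Res_w\mathcal Lq=\sum_{f(z)=w}\Res_z(q/f')$.

The function $q\dot g/f'$ is $O(z^{-2})$ at infinity, so its residues add up to zero. By (\ref{e.linear}), this says that $\langle q,\xi'\rangle=\langle\mathcal Lq,\xi\rangle$. Thus $\mathcal L$ is the transpose of the derivative.

Finally, suppose $\mathcal Lq=\lambda q$ with $q\ne0$, and take a large disc $B$ with $f^{-1}(B)\Subset B$. Then $|\lambda|\int_B|q|\le\int_{f^{-1}(B)}|q|<\int_B|q|$. So all eigenvalues of the derivative have modulus less than $1$, and the lemma follows.
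\end{proof}

\begin{lem}\label{l.alternative}
Let $C^\pm$ be the component of $(p,0)$ in $Z^\pm$, and let $\Gamma^\pm=\{f_{x,t}\mid(x,t)\in C^\pm\}$. For each sign, one of the following holds.
\begin{enumerate}
\item[(i)] $C^\pm$ meets $\{t=1\}$.
\item[(ii)] $C^\pm$ contains a point $(x,0)$ with $x\in\partial\Delta$.
\item[(iii)] The closure of $\Gamma^\pm$ contains the constant map.
\end{enumerate}
\end{lem}

\begin{proof}
This is obvious if $N=1$. Otherwise, suppose that all three fail. Since (iii) fails, $C^\pm$ is compact. Choose a retraction $\kappa:\R^{N-1}\to\Delta$ and put $W(x,t)=x-\Theta^\pm(\kappa(x),t)$. The zero set of $W$ is $Z^\pm$. By Lemma~\ref{l.index}, every point of $C^\pm$ on $\{t=0\}$ has local degree $+1$. This contradicts Lemma~\ref{l.degree}.
\end{proof}

It remains to compare the cycles of $f_{x,t}$ with those of $f_*$.

\begin{lem}\label{l.dominated}
If $(x,t)\in Z^-$, then $f=f_{x,t}$ is dominated by $f_*$.
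\end{lem}

\begin{proof}
Let $Q\subset(-1,1)$ be a cycle of $f$. Since $f$ is piecewise strictly monotone, it induces a map $F$ on the linearly ordered set of germs of one-sided neighbourhoods of points of $Q$. Let $S$ be a cycle of $F$, and let $\rho$ be its pattern. Then $\rho$ is the pattern of $Q$ or a doubling of it, and $\rho=D(Q)$ if $Q$ has negative multiplier. So it suffices to show that $\rho\in\Pat(f_*)$.

Each $a\in S$ lies in exactly one non-degenerate interval $J_{j(a)}$, and $j(a)$ is non-decreasing in $a$. Write $J^*(a)=J^*_{j(a)}$. By Lemma~\ref{l.fixed}(ii),
\[
f_*(J^*(a))\supseteq J^*(Fa).
\]
By the same lemma, $F$ is strictly monotone with direction $s_i$ on the set of $a$ with $J^*(a)\subseteq L_i(f_*)$.

Fix $a_0\in S$, and let $l$ be the least period of its itinerary $(j(F^ka_0))_{k\ge0}$. The points $z$ with $f_*^k(z)\in J^*(F^ka_0)$ for $0\le k\le l$ form an interval $J'\subseteq J^*(a_0)$. The map $f_*^l$ sends $J'$ homeomorphically onto $J^*(a_0)$.

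We claim that $f_*^l$ has a fixed point $z\in J'$ with non-zero derivative. If $f_*^l$ is increasing on $J'$, then $f_*^l-\mathrm{id}$ is $\le0$ at the left endpoint and $\ge0$ at the right one. So there is a fixed point with derivative at least $1$. If $f_*^l$ is decreasing, its fixed point is interior to $J'$, so its orbit avoids $X$ and hence all critical points. This proves the claim. Let $Q^*$ be the cycle of $z$.

Define $\varphi:S\to Q^*$ by $\varphi(F^ka_0)=f_*^k(z)$. Then $\varphi\circ F=f_*\circ\varphi$ and $\varphi(a)\in J^*(a)$. Elements with the same itinerary have the same image.

The map $\varphi$ is non-decreasing. Indeed, suppose $a<b$ have itineraries which first differ at time $k$. The intervals $J^*(F^ka)$ and $J^*(F^kb)$ are ordered in the same way as $F^ka$ and $F^kb$. During the first $k$ steps $F$ and $f_*$ have the same orientations. Pulling back gives $\varphi(a)\le\varphi(b)$.

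A point $y\in Q^*$ is not critical, so the intervals $J_j^*$ containing it lie in one lap. Hence $F$ is strictly monotone on $\varphi^{-1}(y)$, with the orientation of $f_*$ at $y$. The return map of $F$ to this fibre is a monotone cyclic permutation, so the fibres have one or two elements.

In the first case $Q^*$ has pattern $\rho$. In the second case $Q^*$ has negative multiplier and $D(Q^*)=\rho$. Then either $\rho$ is trivial, or $\rho\in\Pat(f_*)$ by Lemma~\ref{l.negative}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.main}]
(b) We use induction on the size of a marking. The set $\Gamma^-$ is connected, contains $f_*$, and consists of maps dominated by $f_*$.

In case (i) of Lemma~\ref{l.alternative}, it meets $\mathcal M$. In case (iii), we add the constant map to it. In case (ii), it contains a critically finite map $f_{x,0}$ with a smaller marking, and we add the connected set given by induction for that map. Its elements are dominated by $f_*$, since $\Pat(f_{x,0})\subseteq\Pat(f_*)$.

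(a) We may assume $\Pi\ne\emptyset$. By Lemma~\ref{l.negative}, for each $\pi\in\Pi$ there is a cycle $Q_\pi$ of $f_*$ with pattern $\pi$ and multiplier $\le0$. We use induction on the size of a marking that contains such cycles.

Choose the labels so that
\[
\prod_{p_j\in Q_\pi}s_{\ell(j)}=-1\qquad\text{for each }\pi\in\Pi .
\]
This is automatic if the multiplier is negative. Otherwise $Q_\pi$ contains a critical point $c_i$, and we may label it either $i$ or $i+1$. By Lemma~\ref{l.fixed}(i), at every point of $Z^+$ we then have
\begin{equation}\label{e.sign}
\prod_{p_j\in Q_\pi}f_{x,t}'(x_j)\le0 .
\end{equation}

Consider the subset of $Z^+$ on which the points $x_j$ with $p_j\in Q_\pi$ are distinct. There they form a cycle of pattern $\pi$. This subset is open. It is also closed, since (\ref{e.sign}) excludes case (ii) of Lemma~\ref{l.limit}. So it contains $C^+$, and every map in $\Gamma^+$ has the required cycles.

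Case (iii) of Lemma~\ref{l.alternative} is impossible, because maps near the constant are contractions. In case (i), $T\in\Gamma^+$. In case (ii), we apply the induction hypothesis to $f_{x,0}$ and its marking $\{x_j\}$.
\end{proof}

\section{Quasiconformal Surgery: Proof of Theorem~\ref{t.patterns}}\label{s.surgery}

To pass from critically finite maps to arbitrary ones, we use the following result.

\begin{thm}[Kozlovski, Shen and van Strien \cite{KSS}]\label{t.kss}
Every real polynomial of degree at least $2$ can be approximated by hyperbolic real polynomials of the same degree.
\end{thm}

It follows that hyperbolic maps are dense in $\cP$. Indeed, consider the maps corresponding to interior points of $V$ whose cycles in $\{\pm1\}$ have multiplier different from $1$. These are dense, since the condition on the multipliers is algebraic and holds at $T$. Every real polynomial of degree $d$ near such a map is conjugate to an element of $\cP$ by an affine map close to the identity.

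We also use a standard straightening procedure \cite{BF}. Let $F:\C\to\C$ be a proper quasiregular map of degree $d$ which commutes with complex conjugation. Suppose that $F$ is holomorphic outside a set which every orbit visits at most once. Pulling back the Beltrami coefficient of $F$ along orbits gives an invariant Beltrami coefficient of the same norm. Let $\psi$ be the quasiconformal map which integrates it and fixes $\pm1$. Then $\psi\circ F\circ\psi^{-1}$ is a real polynomial, the \emph{straightening} of $F$. In both applications below, $F$ maps $I$ into $I$ and has the same branch points, lap orientations and values at $\pm1$ as a given $f\in\cP$. Its straightening therefore lies in $\cP$.

\begin{lem}\label{l.centre}
Every hyperbolic $f\in\cP$ lies in a connected subset of $\cP$ which contains a critically finite or constant map, in which no map has a neutral cycle, and on which $\Pat$ is constant.
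\end{lem}

\begin{proof}
Let $\mathcal U$ be the finite set of Fatou components that meet the forward orbits of the critical values. Each $U\in\mathcal U$ is simply connected, is symmetric about $\R$, and meets $I$. Choose a centre in $U\cap I$, namely the attracting periodic point if $U$ is periodic. Identify $U$ with the unit disc by a symmetric Riemann map which sends the centre to $0$. The points $f(\pm1)$ are periodic, so they are centres if they lie in some $U\in\mathcal U$.

In these coordinates, choose closed discs $B_U$ about $0$ which contain the critical values in $U$ and satisfy $f(B_U)\subset\inte B_{f(U)}$. This can be done first on the non-periodic components, in the order given by the dynamics, and then on the periodic ones by the Schwarz lemma. Choose slightly larger discs $B_U'$ with $f(B'_U)\subseteq B_{f(U)}$.

For $0<\delta\le1$ let $\phi_\delta$ be a diffeomorphism of $\C$ with the following properties. It is the identity outside the $B'_U$, it moves points radially inwards in each $B_U'$, and it equals $z\mapsto\delta z$ on each $B_U$. We take $\phi_\delta$ smooth in $\delta$, with $\phi_1=\mathrm{id}$.

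The map $F_\delta=\phi_\delta\circ f$ sends $I$ into $I$ and agrees with $f$ at $\pm1$. It fails to be holomorphic only where $f$ takes a value in some $B'_U\setminus B_U$, and this happens at most once along any orbit. Let $f_\delta\in\cP$ be its straightening and $\psi_\delta$ the conjugacy. The invariant Beltrami coefficient depends continuously on $\delta$ almost everywhere, with locally uniform bounds. So $f_\delta$ is continuous in $\delta$, and $f_1=f$.

The map $\psi_\delta$ is conformal in the interior of each $B_U$. The forward orbits of the critical values of $f_\delta$ lie in the sets $\psi_\delta(\delta B_U)$ and converge to attracting cycles. So $f_\delta$ is hyperbolic. Each of these sets is surrounded, inside the filled Julia set, by an annulus of modulus $\frac1{2\pi}\log\frac1\delta$.

Let $f_*$ be a limit of the $f_\delta$ along a sequence $\delta\to0$. If $f_*$ is not constant, the filled Julia sets are uniformly bounded along this sequence. The diameters of the sets $\psi_\delta(\delta B_U)$ then tend to zero, so $f_*$ is critically finite. The set $\{f_\delta\}\cup\{f_*\}$ is connected and none of its maps has a neutral cycle. By (\ref{e.local}), $\Pat$ is constant on it.
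\end{proof}

Neutral cycles are handled by a perturbation due to Douady \cite{Do}.

\begin{lem}\label{l.attract}
Every non-constant $f\in\cP$ is the limit of a sequence $f_k\in\cP$ such that each neutral cycle of $f$ in $(-1,1)$ is a limit of attracting cycles of $f_k$ with the same pattern.
\end{lem}

\begin{proof}
Choose a real polynomial $R$ which vanishes to order $d+1$ at $\pm1$ and at the critical points of $f$. We also require $R=0$ and $R'=-f'$ on the finitely many neutral cycles in $(-1,1)$. Take a large disc $B$ about $0$ with $|f(z)|>3|z|$ outside $B$. Let $\chi$ be a smooth radial function equal to $1$ on $B$ and to $0$ outside $2B$.

For small $\delta>0$, the map $F_\delta=f+\delta\chi R$ is quasiregular. It is holomorphic outside $2B\setminus B$, a set which every orbit visits at most once. It has the same critical points, multiplicities and critical values as $f$, because $F_\delta'=f'\cdot(1+\delta R'/f')$ on $B$ and $R'/f'$ is a polynomial. The given neutral cycles are attracting cycles of $F_\delta$.

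The dilatation of $F_\delta$ tends to $1$ as $\delta\to0$. So the conjugacies tend to the identity, and the straightenings tend to $f$. Attracting cycles remain attracting under a topological conjugacy in the plane.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.patterns}]
Trivial patterns impose no condition on $E(\Pi)$, and they make $N(\Pi)$ empty. So we may assume that $\Pi$ is non-empty and consists of non-trivial patterns. Define two subsets:
\begin{itemize}
\item $E'\subseteq E(\Pi)$ consists of the maps which have, for each $\pi\in\Pi$, a cycle of pattern $\pi$ with multiplier different from $1$;
\item $N'\subseteq N(\Pi)$ consists of the maps with no cycle $Q$ of multiplier $-1$ such that $D(Q)\in\Pi$.
\end{itemize}
The set $E'$ is open in $\cP$ by persistence, and $N'$ is open by Lemma~\ref{l.limit}. By Lemma~\ref{l.attract}, $E'$ is dense in $E(\Pi)$.

We claim that $N'$ is dense in $N(\Pi)$. Let $f\in N(\Pi)\setminus N'$, and take $f_k$ from Lemma~\ref{l.attract}. Suppose that $f_k\notin N'$ along a subsequence. Then, for some fixed $\pi\in\Pi$, these maps have cycles $Q_k$ which either have pattern $\pi$, or have multiplier $-1$ and satisfy $D(Q_k)=\pi$. By Lemma~\ref{l.limit}, we may assume that they converge to a cycle $Q$ of $f$ with multiplier $-1$ and $D(Q)=\pi$. Let $m$ be its period.

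The map $f_k$ has a unique cycle of period $m$ near $Q$, and this cycle is attracting. So $Q_k$ has period $2m$. Near a point of $Q$, the increasing diffeomorphism $f_k^{2m}$ therefore has three fixed points, and its derivative at the middle one is less than $1$. By the mean value theorem, its derivative has a positive local minimum. This is impossible, since polynomials satisfying (\ref{e.f}) and their iterates have negative Schwarzian derivative \cite{MS}. The claim follows.

By Theorem~\ref{t.kss}, hyperbolic maps are dense in $E'$ and in $N'$. By Lemma~\ref{l.centre} and Proposition~\ref{p.main}(a), each hyperbolic map in $E'$ is joined to $T$ by a connected subset of $E'$. By Lemma~\ref{l.centre} and Proposition~\ref{p.main}(b), each hyperbolic map in $N'$ is joined within $N'$ to the connected set $\mathcal M\subseteq N'$. Hence $E'$ and $N'$ have dense connected subsets. So they are connected, and so are $E(\Pi)$ and $N(\Pi)$.

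Finally, the intersection of a connected relatively open subset of the convex polytope $V$ with the interior of $V$ is connected and dense in that subset. Since $\cP^\circ$ contains the maps corresponding to the interior of $V$, the sets $E(\Pi)\cap\cP^\circ$ and $N(\Pi)\cap\cP^\circ$ are connected too.
\end{proof}

\section{Periods and Over-Rotation Intervals: Proof of Theorems~\ref{t.periods} and~\ref{t.rotation}}\label{s.levels}

We pass from one-sided conditions to level sets by the following form of unicoherence, compare \cite{St}. Interiors and closures are taken in $\cP$.

\begin{lem}\label{l.intersection}
Let $A,B\subseteq\cP$ be connected, with $A\cup B=\cP$. Suppose that both are closed, or that $\inte A\cup\inte B=\cP$. Then $A\cap B$ is connected.
\end{lem}

\begin{proof}
Otherwise $A\cap B$ lies in a union $O$ of two disjoint open sets and meets both of them. In the first case put $A'=(\cP\setminus B)\cup O$ and $B'=(\cP\setminus A)\cup O$. In the second put $A'=\inte A\cup O$ and $B'=\inte B\cup O$. In both cases $A'\supseteq A$ and $B'\supseteq B$ are open, and $A'\cap B'=O$.

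The components of $A'$ and $B'$ that contain $A$ and $B$ are open and cover the contractible space $\cP$. By the Mayer--Vietoris sequence their intersection is connected. But it contains $A\cap B$ and lies in $O$, which is a contradiction.
\end{proof}

We shall also use the fact that a nested family of compact connected sets has connected intersection.

\begin{proof}[Proof of Theorem~\ref{t.periods}]
Let $U_n$ be the set of maps in $\cP$ with a cycle of period $n$, and let $\Pi_n$ be the finite set of patterns of period $n$. By Theorem~\ref{t.patterns}, the set $U_n=\bigcup_{\pi\in\Pi_n}E(\{\pi\})$ is connected, since all non-empty terms contain $T$. Its complement $N(\Pi_n)$ is connected as well.

Block's stability theorem \cite{Bl} states that if $f$ has a cycle of period $n$, then all maps that are $C^0$-close to $f$ have every period $n'\prec n$. By Lemma~\ref{l.limit}, a map in $\overline{U_n}\setminus U_n$ has a cycle of period $n/2$ with multiplier $-1$, and this cycle persists.

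If $n$ is even but not a power of two, then $n/2\succ n$, so there is no such map. Thus $U_n$ is closed unless $n$ is a power of two. If $n$ is a power of two, then $n'\prec n$ implies $n'\preceq n/2$. In all cases we obtain
\begin{equation}\label{e.nested}
\overline{U_n}\subseteq\inte U_{n'}\qquad\text{whenever }n\succ n'.
\end{equation}

The maps of type $\tau$ form the set $A\cap B$, where
\[
A=\bigcap_{n\preceq\tau}U_n,\qquad B=\bigcap_{n\succ\tau}(\cP\setminus U_n),
\]
and $n$ runs over integers. By Sharkovskii's theorem, $A\cup B=\cP$. There are three cases.

If $\tau=3$, then $A\cap B=U_3$, which is connected.

Suppose $\tau$ is an integer with an immediate predecessor $\tau'\succ\tau$. Then $A=U_\tau$ and $B=\cP\setminus U_{\tau'}$ are connected. By (\ref{e.nested}) their interiors cover $\cP$, so Lemma~\ref{l.intersection} applies.

The remaining types are $\tau=3\cdot2^k$ with $k\ge1$, and $\tau=2^\infty$. Here for every $n\succ\tau$ there is $n'$ with $n\succ n'\succ\tau$. By (\ref{e.nested}),
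\[
B=\bigcap_{n\succ\tau}\overline{\cP\setminus U_n},
\]
so $B$ is compact and connected. The same is true of $A$, which equals the closed set $U_\tau$ if $\tau=3\cdot 2^k$, and equals $\bigcap_k\overline{U_{2^k}}$ if $\tau=2^\infty$. Again Lemma~\ref{l.intersection} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.rotation}]
(a) We first show that a critically finite or constant map $f_*$ is joined to $T$ by a connected set of maps $g$ with $\Pat(g)\supseteq\Pat(f_*)$. If $f_*$ has only trivial patterns, we may take $\cP$ itself.

Otherwise, enumerate the non-trivial patterns of $f_*$. Let $K_n$ be the set of maps in which each of the first $n$ of them is realised by a cycle with multiplier $\le0$. This set is compact by Lemma~\ref{l.limit}. By Proposition~\ref{p.main}(a), the maps $f_*$ and $T$ lie in one component of $K_n$. The intersection of these nested components is the required set.

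Hyperbolic maps are dense in the open set $\{\Phi>t\}$. By Lemma~\ref{l.centre} and the preceding paragraph, each of them is joined to $T$ within this set. So $\{\Phi>t\}$ is connected.

Similarly, by Lemma~\ref{l.centre} and Proposition~\ref{p.main}(b), each hyperbolic map in $\{\Phi<t\}$ is joined within that set to $\mathcal M$. The function $\Phi$ takes its minimum at every point of $\mathcal M$, so $\{\Phi<t\}$ is connected. Consequently
\[
\{\Phi\ge t\}=\bigcap_{t'<t}\overline{\{\Phi>t'\}},\qquad
\{\Phi\le t\}=\bigcap_{t'>t}\overline{\{\Phi<t'\}}
\]
are compact and connected. By Lemma~\ref{l.intersection}, so is $\{\Phi=t\}$.

(b) The function $-r$ is monotone with respect to inclusion of pattern sets, so by (a) we only have to prove continuity. We use the theorem of Blokh and Misiurewicz \cite{BM}. It states that a map with a cycle of over-rotation number $\rho$ has a cycle of over-rotation pair $(p,q)$ for all positive integers $p,q$ with $\rho<p/q\le\frac12$.

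Suppose $r(f)<t\le\frac12$. Then $f$ has infinitely many cycles with over-rotation number less than $t$. One of them is not neutral, and so it persists. Hence $r$ is upper semicontinuous.

Now suppose that $f_k\to f$ and $r(f_k)<p/q<\frac12$, where $p$ and $q$ are coprime. Each $f_k$ has a cycle with over-rotation pair $(p,q)$. Passing to a subsequence, we may assume that these cycles converge and have the same pattern $\pi$.

In a doubling of period at least $4$, the two points of a pair move in the same direction, so both entries of the over-rotation pair are even. Since $q\ge3$, the pattern $\pi$ is therefore not a doubling. By Lemma~\ref{l.limit}, $\pi\in\Pat(f)$, and so $r(f)\le p/q$. Hence $r$ is also lower semicontinuous.
\end{proof}

\end{document}
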